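\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Afp}{\mathbb A_{\mathrm{fin}}^p}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bo}{\mathbf o}
\newcommand{\br}{\mathbf r}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
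\newcommand{\cU}{\mathcal U}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\title[The Hodge standard conjecture for basic cycles]{The Hodge standard conjecture for basic cycles on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the middle-dimensional cycles supported on the basic locus of a compact unitary Shimura variety in characteristic $p$, at a split place. We construct an action of a loop algebra on these varieties by algebraic correspondences. We use it to show that, on the tempered part, the intersection form has the sign predicted by Grothendieck's Hodge standard conjecture, in every rank and dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

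Fix a prime $p$, an integer $n\ge2$ and a CM field $E$ that is unramified at $p$ and in which no place above $p$ is fixed by complex conjugation. Choose a place $w\mid p$ of residue degree $f\ge2$, and put $q=p^f$. This article concerns the special fibers
\[
X_\ba,\qquad \ba=(a_i)_{i\in\ZZ/f\ZZ},\quad 0\le a_i\le n,
\]
over $\FF=\overline{\FF}_p$ of compact unitary Shimura varieties of PEL type with hyperspecial level at $p$. The signature is $(a_i,n-a_i)$ at the $f$ embeddings that induce $w$, and it is definite at the other archimedean places. The scheme $X_\ba$ is smooth and projective of dimension
\[
d=d(\ba)=\sum_i a_i(n-a_i).
\]

Suppose that $\sum_i a_i=nk$ for an integer $0<k<f$. Then $d$ is even, and the \emph{basic locus} of $X_\ba$, where the $w$-divisible group is isoclinic, has pure dimension $d/2$. We call the linear combinations of its irreducible components \emph{basic cycles}. Their classes usually do not come from cycles in characteristic $0$, so complex Hodge theory does not control their intersection numbers. Grothendieck's \emph{Hodge standard conjecture} \cite{Gro69} nevertheless predicts that
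\[
(-1)^{d/2}\,z\cdot z>0
\]
for every rational cycle $z$ of dimension $d/2$ whose class is primitive and non-zero.

\begin{question}
Do basic cycles have the sign predicted by the Hodge standard conjecture?
\end{question}

We first describe the earlier work that is closest to this question.
\begin{itemize}
\item In characteristic $p$ the conjecture is classical for divisors. Ito \cite{Ito05} proves it for the blow-ups of projective space that occur in the reduction of Drinfeld's space, and Ancona \cite{Anc21} proves its numerical form for Abelian fourfolds. The recent preprint \cite{OAI26} obtains it for all Abelian varieties. The motives of the $X_\ba$ are not known to be of Abelian type in general.

\item Tian and Xiao \cite{TX19}, for quaternionic Shimura varieties, and Helm, Tian and Xiao \cite{HTX17}, for $\ba=(1,n-1)$, compute the intersection matrix of basic cycles. They deduce the Tate conjecture for sufficiently general Satake parameters. In those cases the sign can be studied directly from their matrices.

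\item Xiao and Zhu \cite{XZ17} treat Shimura varieties of Hodge type. They describe the components of the basic locus and construct correspondences between different Shimura varieties from the geometric Satake equivalence. They show that the intersection form is non-degenerate for general Satake parameters. As far as we know, its signature has not been determined for general $n$ and $\ba$.

\item Hoff \cite{Hof25} shows that the Siegel modular variety at parahoric level maps smoothly to a stack of truncated chains of displays, and proposes this as a tool for studying its geometry. We follow the same idea of reducing the geometry of chains of isogenies to linear algebra. Our chains change the signature, and first-order deformation theory suffices for them.

\item Ginzburg \cite{Gin91} and Nakajima \cite{Nak98} let Kac--Moody algebras act by correspondences on cotangent bundles of flag varieties and on quiver varieties. Our proofs of the commutator relation and of Theorem~\ref{thm:span} are modeled on \cite{Nak98}. An action of this kind on cohomology is also suggested by \cite{XZ17} together with skew Howe duality \cite{CKL10}.
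\end{itemize}

\subsection{Overview}

All Chow groups have complex coefficients. We consider all signatures with the same sum at once. Shrinking the $i$-th graded piece of the Dieudonn\'e module by length $1$ defines a correspondence that lowers $a_{i-1}$ and raises $a_i$.

\begin{theorem}[\textit{cf.} Theorem~\ref{thm:action}]
Up to explicit scalars, these correspondences and their transposes are the Chevalley generators for an action of the loop algebra $\fsl_f[t,t^{-1}]$ on $\bigsqcup_\ba X_\ba$ by Chow correspondences.
\end{theorem}

Now let $\sum_i a_i=nk$. Let $\bo=(n,\dots,n,0,\dots,0)$, with $k$ entries equal to $n$. Then $S=X_\bo$ is a finite set, and $\CC[S]$ is a space of automorphic forms on definite unitary groups. It is the sum of the eigenspaces $\CC[S]_\alpha$ for the Hecke operators at $w$. These are indexed by Satake parameters, that is, by multisets $\alpha=\{\alpha_1,\dots,\alpha_n\}\subset\CC^\times$. We call $\alpha$ \emph{tempered} if all $|\alpha_j|=1$. The Ramanujan conjecture, proved in this setting in \cite{Car12}, gives temperedness for the forms whose base change to $\mathrm{GL}_n$ is cuspidal.

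Let $\cB_\alpha\subseteq\bigoplus_\ba\CH_{d(\ba)/2}(X_\ba)$ be the submodule generated by $\CC[S]_\alpha$. On $X_\ba$ put
\[
\langle z,z'\rangle=(-1)^{d(\ba)/2}\,z\cdot\overline{z'},
\]
and declare cycles on different $X_\ba$ to be orthogonal. The following is our main result.

\begin{theorem}[\textit{cf.} Theorems~\ref{thm:span} and \ref{thm:main}]
The space of basic cycles is the sum of the $\cB_\alpha$, and these are mutually orthogonal.
\begin{enumerate}
\item The form $\langle\,,\rangle$ is positive semidefinite on $\cB_\alpha$ if and only if $\alpha$ is tempered.
\item Let $n_1,\dots,n_c$ be the multiplicities of the distinct elements of $\alpha$. The rank of the form on the part of $\cB_\alpha$ that lives on $X_\ba$ is $\dim\CC[S]_\alpha$ times the multiplicity of the weight $\ba$ in the $\fsl_f$-module $V(n_1\varpi_k)\otimes\dots\otimes V(n_c\varpi_k)$.
\item If the $\alpha_j$ are distinct, then the form is non-degenerate on $\cB_\alpha$. It is then positive definite when $\alpha$ is tempered.
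\end{enumerate}
\end{theorem}

Here $\varpi_k$ is the $k$-th fundamental weight, and $V(\lambda)$ is the irreducible module of highest weight $\lambda$.

\begin{proof}[Strategy of proof]
The intersection form is contravariant for the loop algebra, and $\CC[S]$ is a space of highest weight vectors. Composing our correspondences once around the cycle $\ZZ/f\ZZ$ gives the Hecke operators at $w$. This identifies the form with the contravariant form coming from $\bigotimes_{j}\bigwedge^k\CC^f$, where $t$ acts on the $j$-th factor by $\pm\alpha_j$. That module is unitary when all $|\alpha_j|=1$.
\end{proof}

For Kottwitz's simple Shimura varieties of prime degree, the only non-tempered forms are characters. This gives a statement with no temperedness hypothesis.

\begin{theorem}[\textit{cf.} Theorem~\ref{thm:simple}]
Suppose that $X_\ba$ is attached to a division algebra of prime degree $n$, as in Section~\ref{subsec:simple}.
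\begin{enumerate}
\item Every primitive basic cycle $z$ satisfies $(-1)^{d/2}z\cdot\overline z\ge0$.
\item If $p>2$ and $w$ is general in the sense of Definition~\ref{def:general}, then the Hodge standard conjecture holds for $X_\ba$, polarized by the Hodge bundle, in every codimension.
\end{enumerate}
\end{theorem}

The second part uses the cases of the Tate conjecture proved in \cite{XZ17}. Outside that situation we do not prove the conjecture for all cycles on $X_\ba$. If $\alpha$ has repeated elements, we do not show that the radical of the form is homologically trivial. We also leave open the non-tempered forms other than characters, the non-split places, and groups of other types.

\section{Chains of lattices and modifications}

Throughout, $F$ and $V$ denote Frobenius and Verschiebung, and Dieudonn\'e theory is contravariant. Points are $\FF$-valued. We write $\beta_i\in\ZZ^{\ZZ/f\ZZ}$ for the vector with entry $1$ at $i-1$, entry $-1$ at $i$, and zeros elsewhere.

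\subsection{The moduli problem}

We fix the following data:
\begin{itemize}
\item a central simple $E$-algebra $B$ of degree $b$, with a positive involution;
\item a $\ZZ_{(p)}$-order $O_B$, stable under the involution, with $O_B\otimes\ZZ_p\cong M_b(O_E\otimes\ZZ_p)$;
\item a non-degenerate skew-Hermitian $B\otimes\Afp$-module that is free of rank $bn$ over $E\otimes\Afp$;
\item a neat compact open subgroup $K^p$ of its similitude group $G(\Afp)$.
\end{itemize}
Consider Abelian schemes $A$ over $\FF$-schemes, up to prime-to-$p$ isogeny, with an $O_B$-action, a prime-to-$p$ polarization up to scalars and a $K^p$-level structure, as in \cite[\S5]{Kot92a}. We choose one place $w'$ from each conjugate pair above $p$ other than $\{w,\overline w\}$, and we require $A[w'^\infty]$ to be \'etale.

By Morita equivalence, $A[w^\infty]=\cG^b$ for a $p$-divisible group $\cG$ of height $nf$ with an action of $\ZZ_q$. The value of its Dieudonn\'e crystal on the base is a sum of vector bundles $H_i$ of rank $n$, for $i\in\ZZ/f\ZZ$, with Hodge filtrations $\omega_i\subseteq H_i$. The maps
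\[
F\colon H_{i-1}^{(p)}\longrightarrow H_i,\qquad V\colon H_i\longrightarrow H_{i-1}^{(p)}
\]
satisfy $\ker F=\im V=\omega_{i-1}^{(p)}$ and $\ker V=\im F$.

\begin{definition}
Let $X_\ba$ be the moduli scheme of such objects with $\operatorname{rk}\omega_i=a_i$ for all $i$. It is empty if some $a_i$ lies outside $[0,n]$.
\end{definition}

The scheme $X_\ba$ is smooth and quasi-projective. It is a disjoint union of special fibers of unitary Shimura varieties. \emph{We assume that all $X_\ba$ are proper.} This holds if $B$ is a division algebra and $b=n$ \cite[\S5]{Kot92a}. It also holds if $E$ has more than two places above $p$, because then the signature is definite somewhere \cite{Lan11}.

We use two standard facts.
\begin{itemize}
\item A $\ZZ_q$-linear quasi-isogeny $\cG\dashrightarrow\cG'$ produces a new object $A'$ of the moduli problem, with the signature of $\cG'$. One modifies $A[w^\infty]$ by the quasi-isogeny and $A[\overline w^\infty]$ by its inverse dual.

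\item Consider finitely many points and some isogenies between their $p$-divisible groups. By the theorems of Serre--Tate and Grothendieck--Messing, deforming this diagram to $\FF[\epsilon]$ amounts to deforming the $\omega_j$ inside the modules $H_j\otimes\FF[\epsilon]$, compatibly with the maps induced by the isogenies. Those maps, and also $F$ and $V$, are constant. In particular,
\begin{equation}\label{eq:KS}
T_{X_\ba}=\bigoplus_{j}\Hom(\omega_j,H_j/\omega_j).
\end{equation}
\end{itemize}\subsection{Chains of lattices}

Let $x$ be a point of $X_\ba$, and let $\bigoplus_iD_i$ be the Dieudonn\'e module of $\cG_x$. For $i\in\ZZ$ put $L_i=V^iD_i\subseteq D_0[1/p]$. Then
\begin{equation}\label{eq:chain}
pL_i\subseteq L_{i+1}\subseteq L_i,\qquad L_{i+f}=V^fL_i.
\end{equation}
Up to a Frobenius twist, $\omega_i\subseteq H_i$ is $L_{i+1}/pL_i\subseteq L_i/pL_i$. The quasi-isogenies from $\cG_x$ correspond to the chains of lattices that satisfy \eqref{eq:chain}. This set of chains is closed under termwise sums and intersections.

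If the $L_j$ with $j\not\equiv i\pmod f$ are kept fixed, then $L_i$ may be replaced by any lattice between $L_{i+1}+pL_{i-1}$ and $L_{i-1}\cap p^{-1}L_{i+1}$. We call this a \emph{modification at $i$}. Put
\[
\varepsilon_i(x)=\dim\,(L_{i-1}\cap p^{-1}L_{i+1})/L_i,\qquad
\varphi_i(x)=\dim L_i/(L_{i+1}+pL_{i-1}).
\]
These are the dimensions of the kernel and of the cokernel of $V\colon\omega_i\to\omega_{i-1}^{(p)}$ at $x$. Hence they are upper semicontinuous, and
\[
\varphi_i-\varepsilon_i=a_{i-1}-a_i.
\]

\subsection{Moduli of modifications}

Fix $\ba$, $i$ and $r\ge0$. Put $m=a_{i-1}-a_i$ and $\ba'=\ba-r\beta_i$. Then
\begin{equation}\label{eq:dim}
d(\ba')=d(\ba)+2r(m-r).
\end{equation}

The $\ZZ_q$-stable finite locally free subgroups of $\cG[p]$ form a projective $X_\ba$-scheme. Over it we have an isogeny $\cG\to\cG'$ and an isogeny $\cG'\to\cG$ whose compositions are $p$. The induced maps $H'_j\to H_j$ and $H_j\to H'_j$ have complementary ranks at every point. So they have locally constant rank, and their images are subbundles; see \cite[Lemma~2.1]{Hof25}.

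\begin{definition}
Let $Y=Y_i^r(\ba)$ be the open and closed subscheme on which $H'_j\to H_j$ is an isomorphism for $j\ne i$ and $u\colon H'_i\to H_i$ has corank $r$. It has proper projections
\[
X_\ba\xleftarrow{\ \pi\ }Y\xrightarrow{\ \pi'\ }X_{\ba'}.
\]
Its points are the modifications at $i$ that shrink $L_i$ by length $r$.
\end{definition}

On $Y$ we identify $H'_j$ with $H_j$ for $j\ne i$.

\begin{lemma}\label{lem:bundles}
The following statements hold on $Y$.
\begin{itemize}
\item $\omega'_j=\omega_j$ for $j\ne i-1,i$.
\item $\omega'_{i-1}\subseteq\omega_{i-1}$, and the quotient $\cR$ is a vector bundle of rank $r$.
\item $\omega_i=u(\omega'_i)$ and $\omega'_i=u^{-1}(\omega_i)$.
\item The maps $F'$ and $V$ induce isomorphisms $\cR^{(p)}\cong\ker u$ and $\coker u\cong\cR^{(p)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Isogenies respect Hodge filtrations, so the first two statements follow by comparing ranks. The map $u\colon\omega'_i\to\omega_i$ is surjective, because at a point it is $L_{i+1}/pL'_i\to L_{i+1}/pL_i$. Its kernel is a subbundle of rank $r$ of $\ker u$, and hence equals $\ker u$. This gives the third statement.

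The map $F'$ has kernel $\omega_{i-1}'^{(p)}$, and $uF'=F$ has kernel $\omega_{i-1}^{(p)}$. So $F'$ embeds $\cR^{(p)}$ as a subbundle of $\ker u$. Likewise $Vu=V'$, so $V$ induces a surjection $\coker u\to\cR^{(p)}$. All these bundles have rank $r$.
\end{proof}

\begin{proposition}\label{prop:Y}
The scheme $Y$ is smooth of dimension $d(\ba)+r(m-r)=(d(\ba)+d(\ba'))/2$. Moreover:
\begin{enumerate}
\item The tangent spaces of $Y$ decompose over $j\in\ZZ/f\ZZ$, compatibly with \eqref{eq:KS}. On the $j$-th summand, $d\pi$ and $d\pi'$ are injective if $j\ne i-1$ and surjective if $j\ne i$. On the $i$-th summand their cokernels are
\[
\Hom(\omega_i,\coker u)\quad\text{and}\quad\Hom(\ker u,H'_i/\omega'_i).
\]
\item In the Grassmann bundle of rank $r$ quotients $\cR$ of $\omega_{i-1}$ over $X_\ba$, the scheme $Y$ is the zero scheme of $V\colon\omega_i\to\cR^{(p)}$.
\item In the Grassmann bundle of rank $r$ subbundles $\cR$ of $H'_{i-1}/\omega'_{i-1}$ over $X_{\ba'}$, it is the zero scheme of $F'\colon\cR^{(p)}\to H'_i/\omega'_i$.
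\end{enumerate}
The sections in \textup{(2)} and \textup{(3)} are transversal to the zero section.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bundles} and deformation theory, a tangent vector to $Y$ consists of
\begin{itemize}
\item a deformation of $\omega_j$ for each $j\ne i-1,i$,
\item a deformation of the flag $\omega'_{i-1}\subseteq\omega_{i-1}$,
\item a deformation of $\omega_i$ inside $\im u$, or equivalently of $\omega'_i$ containing $\ker u$.
\end{itemize}
This proves (1).

To first order, the surjection $H_i\to\cR^{(p)}$ in (2) is constant, while $\omega_i$ moves freely. So the section is transversal, and its zero scheme $Y^0$ is smooth of dimension $d(\ba)+r(a_{i-1}-r)-ra_i$.

Lemma~\ref{lem:bundles} gives a proper morphism $Y\to Y^0$, which is injective on tangent spaces. It is also bijective on points. Indeed, quotients of $L_i/pL_{i-1}$ correspond to lattices $pL_{i-1}\subseteq L'_i\subseteq L_i$, and the section vanishes exactly when $L_{i+1}\subseteq L'_i$. Thus $Y\to Y^0$ is a surjective closed immersion into a reduced scheme, and hence an isomorphism. The proof of (3) is the same, with the subspace $F'(\cR^{(p)})$ constant and $\omega'_i$ moving freely.
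\end{proof}

\section{The action of the loop algebra}

In this section $\ba$ runs through the signatures with some fixed sum. We work in the algebra of correspondences
\[
\cC=\bigoplus_{\ba,\bb}\CH_{(d(\ba)+d(\bb))/2}(X_\ba\times X_\bb).
\]
Let $y_i^{[r]}\in\cC$ be the sum over $\ba$ of the images of the classes $[Y_i^r(\ba)]$, so that it acts by $\pi'_*\pi^*$. Put $y_i=y_i^{[1]}$, and write $y_i^\top$ for its transpose. The composition of two such correspondences is the push-forward of the refined intersection class on their fiber product.

\subsection{Powers}

\begin{lemma}\label{lem:powers}
We have $y_i^r=(-p)^{r(r-1)/2}\,r!\;y_i^{[r]}$.
\end{lemma}

\begin{proof}
It suffices to show that $y_i\,y_i^{[r-1]}=(-p)^{r-1}r\,y_i^{[r]}$. Let $W$ be the fiber product. It parametrizes modifications $L_i\supseteq L'_i\supseteq L''_i$ of colengths $r-1$ and $1$, with maps $u\colon H'_i\to H_i$ and $u'\colon H''_i\to H'_i$.

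Let $P\to Y_i^r(\ba)$ be the bundle of lines $\ell$ in $\cR=\omega_{i-1}/\omega''_{i-1}$. Taking $\ell=\omega'_{i-1}/\omega''_{i-1}$ defines a proper bijection $W_{\mathrm{red}}\to P$. A tangent vector to $W$ deforms the flag $\omega''_{i-1}\subseteq\omega'_{i-1}\subseteq\omega_{i-1}$, deforms $\omega_i$ inside $\im(uu')$, and deforms the other $\omega_j$. It is determined by these data, which describe a tangent vector to $P$. Hence $W$ is smooth and $W\cong P$.

By Proposition~\ref{prop:Y}(1) and Lemma~\ref{lem:bundles}, the excess bundle of the fiber product is
\[
\Hom(\ker u,\coker u')\cong\Hom(\cR/\ell,\ell)^{(p)}.
\]
This is the Frobenius pullback of the relative cotangent bundle of $P$. Its top Chern class has degree $(-p)^{r-1}r$ on the fibers $\PP^{r-1}$. The excess intersection formula \cite[Theorem~6.3]{Ful98} gives the claim.
\end{proof}

\subsection{Commutators}

\begin{proposition}\label{prop:comm}
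For $i\ne j$ we have $y_i^\top y_j=y_j\,y_i^\top$. On $X_\ba$, with $m=a_{i-1}-a_i$, we have
\[
y_i^\top y_i-y_i\,y_i^\top=(-1)^{m-1}\,m\,p^{n-1}\cdot\mathrm{id}.
\]
\end{proposition}

\begin{proof}
Let $\cI$ be the projective $X_\ba$-scheme of $\ZZ_q$-linear quasi-isogenies $\rho$ from $\cG$ such that $p\rho$ and $p\rho^{-1}$ are isogenies. Let $\Delta\subseteq\cI$ be the identity section.

For arbitrary $i$ and $j$, let $W_1$ and $W_2$ be the fiber products that compute $y_i^\top y_j$ and $y_jy_i^\top$. On $W_1$ one first shrinks at $j$ and then enlarges at $i$; on $W_2$ the order is reversed. Both schemes map properly to $\cI$, and we compare the two classes there.

\emph{Step 1: the classes agree outside $\Delta$.} Let $L$ and $\widetilde L\ne L$ be the initial and final chains. The middle chain is $L\cap\widetilde L$ on $W_1$ and $L+\widetilde L$ on $W_2$. So outside $\Delta$ both maps are injective on points and have the same image. We claim that there both fiber products are transversal and both maps are injective on tangent spaces. Then $W_1$ and $W_2$ define the same smooth closed subscheme of $\cI\setminus\Delta$, and Step~1 follows.

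Suppose first that $i\ne j$, and use Proposition~\ref{prop:Y}(1). The two differentials into the middle variety fail to be surjective only in the different summands $i$ and $j$. This gives transversality. The deformation of the middle $\omega_l$ is determined by one end if $l\ne j-1$ and by the other end if $l\ne i-1$. This gives injectivity.

Now suppose that $i=j$. On $W_1$, the two lines $\ker u$ and $\ker\widetilde u$ in the middle $\omega_i$ are distinct. So the conditions that $\omega_i$ contain them are independent, which gives transversality. The middle $\omega_{i-1}$ is the intersection of the two outer ones, which gives injectivity. On $W_2$, the hyperplanes $\im u$ and $\im\widetilde u$ are distinct, and the middle $\omega_{i-1}$ is the sum of the outer ones. The same conclusions follow.

If $i\ne j$, the images do not meet $\Delta$, and we are done. If $i=j$, the difference of the two classes is a linear combination of the components of $\Delta$. We compute its coefficients over a dense open subset of $X_\ba$.

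\emph{Step 2: reduction to an Euler class.} Exchanging $w$ and $\overline w$ replaces $\cG$ by its dual, $m$ by $-m$ and $y_i$ by $y_i^\top$. So we may assume that $m\ge0$.

The locus $X^\circ=\{\varepsilon_i=0\}$ is open. It is dense, because its complement is the image of $Y_i^{m+1}(\ba)$, which has dimension $d(\ba)-m-1$. Over $X^\circ$ the scheme $W_2$ is empty, and so is $W_1$ if $m=0$. Assume that $m>0$, and let $Y^\circ\subseteq Y_i^1(\ba)$ be the preimage of $X^\circ$. Put $\ell=\cR$ and $N=H'_{i-1}/\omega'_{i-1}$.

On $Y^\circ$ the map
\[
\psi=F'\colon N^{(p)}\longrightarrow H'_i/\omega'_i
\]
kills $\ell^{(p)}$. At every point its kernel has dimension $1$, the value of $\varepsilon_i$ for the smaller chain. So $\psi$ embeds $(N/\ell)^{(p)}$, which has rank $n-a_{i-1}$, as a subbundle.

By Proposition~\ref{prop:Y}(3), the refined class of $W_1$ is the localized top Chern class \cite[\S14.1]{Ful98} of the section $\psi\colon\widetilde\ell^{(p)}\to H'_i/\omega'_i$ on the bundle of lines $\widetilde\ell\subseteq N$ over $Y^\circ$. This section takes values in $(N/\ell)^{(p)}$. There it is given by the $p$-th powers of the equations for $\widetilde\ell=\ell$. Hence the refined class is
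\begin{equation}\label{eq:euler}
p^{\,n-a_{i-1}}\;c_{m-1}\bigl(\Hom(\ell^{(p)},\coker\psi)\bigr)\cap[Y^\circ].
\end{equation}

\emph{Step 3: its degree.} Let $Q=\omega_{i-1}^{(p)}/V\omega_i$, a vector bundle of rank $m$ on $X^\circ$. The map $V'$ identifies $\coker\psi$ with $\omega_{i-1}'^{(p)}/V\omega_i$. So there is an exact sequence
\[
0\longrightarrow\coker\psi\longrightarrow Q\longrightarrow\ell^{(p)}\longrightarrow0.
\]
Put $\xi=c_1(\ell)$. On a fiber over $X^\circ$, the Chern class in \eqref{eq:euler} is therefore $m(-p\xi)^{m-1}$. By Proposition~\ref{prop:Y}(2), that fiber has class $(p\xi)^{a_i}$ in $\PP^{a_{i-1}-1}$, where $\xi$ is the hyperplane class. The coefficient of $\Delta$ is thus
\[
p^{\,n-a_{i-1}}\cdot m(-p)^{m-1}\cdot p^{a_i}=(-1)^{m-1}m\,p^{n-1}.\qedhere
\]
\end{proof}

\subsection{The action}

Let $v_0,\dots,v_{f-1}$ be the standard basis of $\CC^f$, with matrix units $E_{ij}$. The loop algebra $\fsl_f[t,t^{-1}]$ has the Chevalley generators
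\[
x_i^-=E_{i,i-1},\quad x_i^+=E_{i-1,i}\quad(0<i<f),\qquad
x_0^-=tE_{0,f-1},\quad x_0^+=t^{-1}E_{f-1,0}.
\]
Put $h_i=[x_i^+,x_i^-]$. Let $\cU$ be the enveloping algebra, and let $g\mapsto g^\dagger$ be its conjugate-linear anti-involution that exchanges $x_i^+$ and $x_i^-$.

\begin{theorem}\label{thm:action}
There is an algebra homomorphism $\cU\to\cC$ under which, as correspondences with source $X_\ba$,
\[
x_i^-=(-1)^{a_i}p^{(1-n)/2}\,y_i,\qquad
x_i^+=(-1)^{a_{i-1}}p^{(1-n)/2}\,y_i^\top,\qquad
h_i=a_{i-1}-a_i.
\]
\end{theorem}

\begin{proof}
Let $(A_{ij})$ be the Cartan matrix of type $A_{f-1}^{(1)}$. By \cite[Theorems~7.4 and 9.11]{Kac90}, we must check the Chevalley--Serre relations and the relation $\sum_ih_i=0$. The latter is clear, and so are $[h_i,h_j]=0$ and $[h_i,x_j^\pm]=\pm A_{ij}x_j^\pm$.

On $X_\ba$, both $x_i^+x_i^-$ and $x_i^-x_i^+$ carry the sign $(-1)^{a_{i-1}+a_i-1}$. For $i\ne j$, both $x_i^+x_j^-$ and $x_j^-x_i^+$ carry the sign $(-1)^{a_{i-1}+a_j+\delta_{j,i-1}}$. So Proposition~\ref{prop:comm} gives $[x_i^+,x_j^-]=\delta_{ij}h_i$.

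Let $i\ne j$. For the adjoint action of the $i$-th copy of $\fsl_2$ on $\cC$, the element $x_j^-$ is a highest weight vector of weight $-A_{ij}$. Since $(x_i^-)^{n+1}=0$, the module it generates is finite-dimensional. Hence $(\operatorname{ad}x_i^-)^{1-A_{ij}}x_j^-=0$. The same argument applies to the $x_i^+$.
\end{proof}

By Lemma~\ref{lem:powers}, the divided powers with source $X_\ba$ are
\begin{equation}\label{eq:divided}
(x_i^-)^r/r!=(-1)^{ra_i}\,p^{-r(n-r)/2}\;y_i^{[r]}.
\end{equation}

\begin{remark}\label{rmk:hecke}
The schemes $Y_i^r(\ba)$ are compatible with change of $K^p$ and with the action of $G(\Afp)$. So the action of $\cU$ commutes with the prime-to-$p$ Hecke action.
\end{remark}

\section{Basic cycles}

From now on $\sum_ia_i=nk$ with $0<k<f$. The signature $\bo$ has $o_0=\dots=o_{k-1}=n$, and $S=X_\bo$. We put $\Phi=p^{k-f}V^f$. A point is basic if and only if $\Phi$ is isoclinic of slope $0$. The points of $S$ are those whose chain satisfies
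\begin{equation}\label{eq:S}
\Phi L_0=L_0,\qquad L_i=p^{\max(0,i-k)}L_0\quad(0\le i\le f).
\end{equation}

The algebra $\cU$ acts on $M=\bigoplus_\ba\CH_{d(\ba)/2}(X_\ba)$. The summands are the weight spaces, and the summand for $\bo$ is $\CC[S]$, of weight $n\varpi_k$.

\subsection{The components of the basic locus}

For a point $x$, let $R_i(x)$ be obtained by replacing $L_i$ with $L_{i-1}\cap p^{-1}L_{i+1}$. This is the largest modification at $i$, and it enlarges $L_i$ by length $\varepsilon_i(x)$.

\begin{lemma}\label{lem:word}
There is a sequence $i_1,\dots,i_N$ such that $R_{i_N}\cdots R_{i_1}(x)\in S$ for every basic point $x$ of every $X_\ba$.
\end{lemma}

\begin{proof}
Apply $R_1,\dots,R_{f-1}$ in turn, and repeat this $nf^2$ times. The lattices $L_0$ and $L_f$ do not change, and the others increase subject to $p^iL_0\subseteq L_i\subseteq L_0$. So we reach a chain with $L_i=L_{i-1}\cap p^{-1}L_{i+1}$ for $0<i<f$. Ascending induction on $i$ gives $L_i=L_0\cap p^{-1}L_{i+1}$. Descending induction then gives
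\[
L_i=L_0\cap p^{i-f}L_f=L_0\cap p^{i-k}\Phi L_0\qquad(0\le i\le f).
\]
In particular $L_k=L_0\cap\Phi L_0$. Call this procedure a round based at $0$.

Perform rounds based at $0,k,2k,\dots$. After $j$ rounds, the lattice of index $jk$ is $\bigcap_{l=0}^j\Phi^l\Lambda$, where $\Lambda$ is the original $L_0$. Since $\Phi$ is isoclinic of slope $0$, this lattice is $\Phi$-stable for $j\ge n-1$. This is \cite[Proposition~2.17]{RZ96}, the analogous statement for sums, applied to the dual lattice. So after $nf$ rounds $L_0$ is $\Phi$-stable, and one more round based at $0$ gives \eqref{eq:S}.
\end{proof}

\begin{theorem}\label{thm:span}
The basic locus of $X_\ba$ has pure dimension $d(\ba)/2$. As $\ba$ varies, the classes of its irreducible components span the submodule $\cU\cdot\CC[S]$ of $M$.
\end{theorem}

The dimension formula is known \cite{XZ17}; it comes out of the proof.

\begin{proof}
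For $0\le l\le N$, define the \emph{$l$-string} of a point to be the sequence of lengths by which it is enlarged when we apply $R_{i_{l+1}},\dots,R_{i_N}$ in turn. Fix $\br=(r_1,\dots,r_N)$ and $s\in S$. Let $C_l=C_l(\br,s)$ be the set of points that have $l$-string $(r_{l+1},\dots,r_N)$ and are carried to $s$. It lies in a single $X_\bb$. By Lemma~\ref{lem:word}, the basic locus is the finite disjoint union of the sets $C_0(\br,s)$.

Consider the step from $l$ to $l-1$. Write $i=i_l$, $r=r_l$ and $m=b_{i-1}-b_i$. Let $\pi$ and $\pi'$ be the projections of $Y_i^r(\bb)$, and let $X^\circ=\{\varepsilon_i=0\}\subseteq X_\bb$. We have the following:
\begin{itemize}
\item $\varepsilon_i\circ\pi'=\varepsilon_i\circ\pi+r$. So $\pi^{-1}(X^\circ)$ is the preimage under $\pi'$ of the open set $\{\varepsilon_i\le r\}$. It maps properly to that set, and homeomorphically onto $\{\varepsilon_i=r\}$.
\item The fibers of $\pi$ over $X^\circ$ are empty if $r>m$. Otherwise they are homeomorphic to Grassmannians of dimension $r(m-r)$. This is the difference of the dimensions of the two smooth schemes, so $\pi$ is flat over $X^\circ$.
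\item $C_{l-1}=\pi'(\pi^{-1}(C_l\cap X^\circ))$.
\end{itemize}
Starting from $C_N=\{s\}$ and using \eqref{eq:dim}, we see that each $C_l$ is locally closed. It is either empty or irreducible of half the ambient dimension. This proves the first assertion, and the components of the basic locus are the closures of the non-empty $C_0(\br,s)$. Modifications preserve the basic locus, so $\cU\cdot\CC[S]$ lies in the span of these components.

For the converse, suppose that $C_0(\br,s)$ is non-empty. Put
\[
\gamma_l=y_{i_{l+1}}^{[r_{l+1}]}\cdots y_{i_N}^{[r_N]}\,[s].
\]
This class lies in $\cU\cdot\CC[S]$ by \eqref{eq:divided}. It has a refinement supported on the closed set $Z_l$ defined by $Z_N=\{s\}$ and $Z_{l-1}=\pi'(\pi^{-1}Z_l)$. We claim that
\begin{itemize}
\item $C_l$ is open in $Z_l$, and $\gamma_l$ restricts to a positive multiple of $[C_l]$;
\item every point of $Z_l\setminus C_l$ has $l$-string lexicographically larger than $(r_{l+1},\dots,r_N)$.
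\end{itemize}
This is clear for $l=N$. Assume it for $l$. On $Z_{l-1}$ we have $\varepsilon_i\ge r$, and points with $\varepsilon_i>r$ have a larger string. The remaining open subset is $\pi'(\pi^{-1}(Z_l\cap X^\circ))$. On it $R_i$ is given by $\pi$, and $\gamma_{l-1}$ arises from $\gamma_l$ by flat pullback and push-forward along a proper injection. This proves the claim for $l-1$.

Thus $\gamma_0$ is a positive multiple of the class of $\overline{C_0(\br,s)}$, plus a combination of components $\overline{C_0(\br',s')}$ with $\br'>\br$. There are finitely many strings, so descending induction on $\br$ completes the proof.
\end{proof}

\subsection{Hecke operators}

For $1\le r\le n$ and $s\in S$, let $T_r[s]$ be the sum of the points of $S$ defined by the $\Phi$-stable lattices $pL_0\subseteq L'_0\subseteq L_0$ of colength $r$. These are the standard Hecke operators for $\mathrm{GL}_n(E_w)$. A joint eigenvector has Satake parameter $\alpha$ if the eigenvalue of $T_r$ is $q^{r(n-r)/2}e_r(\alpha)$ for all $r$. Here $e_r$ is the $r$-th elementary symmetric polynomial.

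Let $g_r\in\cU$ be the product of the divided powers $(x_i^-)^r/r!$, applied in the order
\begin{equation}\label{eq:order}
i=k,\ k+1,\ \dots,\ f-1,\quad\text{and then}\quad i=k-1,\ k-2,\ \dots,\ 0.
\end{equation}

\begin{proposition}\label{prop:hecke}
On $\CC[S]$ we have $g_r=(-1)^{kr(n-1)}q^{-r(n-r)/2}\,T_r$.
\end{proposition}

\begin{proof}
Let $W$ be the fiber product of the $f$ correspondences $Y_i^r$. A point of $W$ shrinks each $L_i$ once and ends in $S$. It is therefore determined by its starting point and a lattice $L'_0$ as in the definition of $T_r$.

Conversely, take such an $L'_0$ and define the $L'_i$ by \eqref{eq:S}. Replace the $L_i$ by the $L'_i$ one at a time. The intermediate chains satisfy \eqref{eq:chain} provided that $i+1$ is treated before $i$ for $0\le i<k$, and $i$ before $i+1$ for $k\le i<f$. The order \eqref{eq:order} has this property.

The tangent spaces of $W$ vanish. Indeed, by Proposition~\ref{prop:Y}(1), the deformation of $\omega_j$ is determined by the initial point until the modification at $j+1$. After that it is determined by the final point. Both points are rigid. So $W$ is reduced of the expected dimension $0$, and the product of the $y_i^{[r]}$ is $T_r$.

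When the $i$-th operator is applied, $a_i=0$ if $k\le i<f$ and $a_i=n-r$ if $0\le i<k$. Now use \eqref{eq:divided} and $r(n-r)\equiv r(n-1)\pmod2$.
\end{proof}

\section{Application to the Hodge standard conjecture}

We keep the assumption $\sum_ia_i=nk$, and we give $M$ the Hermitian form $\langle\,,\rangle$ from the introduction. On $\CC[S]$ it is the standard positive definite form.

\subsection{The sign of the intersection form}

\begin{lemma}\label{lem:contra}
For $g\in\cU$ and $z,z'\in M$ we have $\langle gz,z'\rangle=\langle z,g^\dagger z'\rangle$.
\end{lemma}

\begin{proof}
It suffices to take $g=x_i^-$, with $z$ on $X_\ba$ and $z'$ on $X_{\ba'}$, where $\ba'=\ba-\beta_i$. The projection formula gives $y_iz\cdot\overline{z'}=z\cdot\overline{y_i^\top z'}$. The signs agree because $d(\ba')/2+a_i=d(\ba)/2+a'_{i-1}$, by \eqref{eq:dim}.
\end{proof}

For $\zeta=(\zeta_1,\dots,\zeta_n)\in(\CC^\times)^n$, let
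\[
W(\zeta)=\textstyle\bigotimes_{j=1}^n\bigwedge^k\CC^f,
\]
where the loop algebra acts on the $j$-th factor by evaluation at $t=\zeta_j$. Let $v_\zeta=(v_0\wedge\dots\wedge v_{k-1})^{\otimes n}$. We write $\mathfrak h$ and $\mathfrak n$ for the diagonal and the strictly upper triangular subalgebra of $\fsl_f$.

We need the following results of Chari and Pressley \cite{CP86,CP01}; see also \cite{CFK10}.

\begin{proposition}\label{prop:CP}
Let $M'$ be a $\cU$-module that is a sum of finitely many $\mathfrak h$-weight spaces, all of weight at most $n\varpi_k$.
\begin{enumerate}
\item The algebra $U(\mathfrak h[t,t^{-1}])$ acts on the weight space of $n\varpi_k$ through its quotient
\[
\CC[\zeta_1^{\pm1},\dots,\zeta_n^{\pm1}]^{S_n},\qquad h\otimes t^l\longmapsto\varpi_k(h)\sum_j\zeta_j^l.
\]
\item Let $\phi$ be an eigenvector in that weight space with eigenvalue $\zeta$. Then $\cU\phi$ has a unique irreducible quotient. As an $\fsl_f$-module this quotient is $\bigotimes_lV(n_l\varpi_k)$, where the $n_l$ are the multiplicities of the distinct $\zeta_j$.
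\item If the $\zeta_j$ are distinct, then $\cU\phi$ is irreducible.
\end{enumerate}
\end{proposition}

This applies to $M$. By the Poincar\'e--Birkhoff--Witt theorem, an element $g\in\cU$ of weight $0$ is congruent modulo $\cU\,\mathfrak n[t,t^{-1}]$ to an element of $U(\mathfrak h[t,t^{-1}])$. So it acts on $\CC[S]$ through a symmetric Laurent polynomial $\chi_g$. The same polynomial satisfies
\[
g\,v_\zeta=\chi_g(\zeta)\,v_\zeta.
\]

\begin{lemma}\label{lem:roots}
The space $\CC[S]$ is the orthogonal sum of the $\CC[S]_\alpha$. An element $g\in\cU$ of weight $0$ acts on $\CC[S]_\alpha$ by the scalar $\chi_g(\zeta)$, where $\zeta=(-1)^{kn-1}\alpha$.
\end{lemma}

\begin{proof}
The algebra $U(\mathfrak h[t,t^{-1}])$ is commutative and stable under $\dagger$. By Lemma~\ref{lem:contra} it has an orthonormal eigenbasis in $\CC[S]$. We must relate its eigenvalues $\zeta$ to $\alpha$.

On $W(\zeta)$, the operator $(x_i^-)^r/r!$ is the sum, over all sets of $r$ factors, of $x_i^-$ applied to each factor in the set. The vector $v_0\wedge\dots\wedge v_{k-1}$ is killed by $x_i^-$ for $i\ne k$. So in $g_rv_\zeta$ the same set of factors is used at every step. In the $j$-th factor the sequence \eqref{eq:order} produces
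\[
\zeta_j\,v_1\wedge\dots\wedge v_{k-1}\wedge v_0=(-1)^{k-1}\zeta_j\,v_0\wedge\dots\wedge v_{k-1}.
\]
Thus $\chi_{g_r}=(-1)^{(k-1)r}e_r$. Proposition~\ref{prop:hecke} now gives $e_r(\zeta)=(-1)^{(kn-1)r}e_r(\alpha)$ for all $r$.
\end{proof}

By Theorem~\ref{thm:span}, the space of basic cycles is the sum of the modules $\cB_\alpha=\cU\cdot\CC[S]_\alpha$.

\begin{theorem}\label{thm:main}
The $\cB_\alpha$ are mutually orthogonal. Suppose that $\CC[S]_\alpha\ne0$.
\begin{enumerate}
\item If $\alpha$ is tempered, then $\langle\,,\rangle$ is positive semidefinite on $\cB_\alpha$. Otherwise it takes negative values already on the part of $\cB_\alpha$ on $X_{\bo-\beta_k}$.
\item Its rank on the part of $\cB_\alpha$ on $X_\ba$ is $\dim\CC[S]_\alpha$ times the multiplicity of $\ba$ in $\bigotimes_lV(n_l\varpi_k)$, where the $n_l$ are the multiplicities in $\alpha$.
\item If the $\alpha_j$ are distinct, then it is non-degenerate on $\cB_\alpha$. In particular, rational and numerical equivalence agree on $\cB_\alpha$.
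\end{enumerate}
\end{theorem}

\begin{proof}
Choose an orthonormal basis of $\CC[S]$ that consists of eigenvectors. Let $\phi\in\CC[S]_\alpha$ and $\phi'$ be members of it, and put $\zeta=(-1)^{kn-1}\alpha$. For $g,g'\in\cU$ of the same weight, Lemmas~\ref{lem:contra} and \ref{lem:roots} give
\begin{equation}\label{eq:gram}
\langle g\phi,g'\phi'\rangle=\chi_{g'^\dagger g}(\zeta)\,\langle\phi,\phi'\rangle.
\end{equation}
So the modules $\cU\phi$ are mutually orthogonal, and it suffices to study one of them.

(1) Suppose that all $|\zeta_j|=1$. Then $x_i^+$ and $x_i^-$ are adjoint for the standard inner product on $W(\zeta)$, also when $i=0$. Hence, for $g$ homogeneous,
\[
\langle g\phi,g\phi\rangle=\chi_{g^\dagger g}(\zeta)=\|g\,v_\zeta\|^2\ge0.
\]
Different weight spaces are orthogonal, so the form is positive semidefinite on $\cU\phi$.

For the converse, note that $(h\otimes t^l)^\dagger=h\otimes t^{-l}$ for real $h$. So the multiset $\zeta$ is stable under $\zeta_j\mapsto1/\overline{\zeta_j}$. For a Laurent polynomial $P$ and $g=x_k^-\otimes P(t)$, formula \eqref{eq:gram} reads
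\[
\langle g\phi,g\phi\rangle=\sum_jP(\zeta_j)\,\overline{P(1/\overline{\zeta_j})}.
\]
If $|\zeta_1|\ne1$, choose $P$ with value $1$ at $\zeta_1$, value $-1$ at $1/\overline{\zeta_1}$, and value $0$ at the other elements of $\zeta$. Then the sum is negative.

(2), (3) The weight space of $n\varpi_k$ in $\cU\phi$ is $\CC\phi$. A proper submodule meets it trivially, so it is orthogonal to $\phi$. By Lemma~\ref{lem:contra} it is then orthogonal to all of $\cU\phi$. The radical of the form is itself a proper submodule, so it is the unique maximal one. Now apply Proposition~\ref{prop:CP}(2) and (3).
\end{proof}

\begin{remark}
For $n=f=2$, the variety $X_{(1,1)}$ is a surface, and its basic locus consists of two families of projective lines. Propositions~\ref{prop:comm} and \ref{prop:hecke} recover the familiar intersection matrix
\[
\begin{pmatrix}-2p&T_1\\T_1^\dagger&-2p\end{pmatrix};
\]
compare \cite{TX19}. Its sign is governed by the Ramanujan bound $|T_1|\le2p$. For non-tempered $\alpha$, Theorem~\ref{thm:main} does not contradict the Hodge standard conjecture, since the cycles need not be primitive.
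\end{remark}

\subsection{Simple Shimura varieties}\label{subsec:simple}

Assume now that $E$ contains an imaginary quadratic field, that $n$ is prime, and that $B$ is a division algebra of degree $b=n$. Fix $\ba$ with $d=d(\ba)>0$. Let $\eta=\sum_ic_1(\omega_i)$, which is numerically a positive multiple of the ample Hodge class.

We use $\ell$-adic cohomology for a prime $\ell\ne p$, with a fixed isomorphism $\overline\QQ_\ell\cong\CC$. A class is \emph{invariant} if its pullback to the prime-to-$p$ tower is fixed by $G^{\mathrm{der}}(\Afp)$. A cycle is \emph{tautological} if on each connected component it is a polynomial in the Chern classes of the $\omega_i$.

\begin{definition}\label{def:general}
We call $w$ \emph{general} if the following holds for the Satake parameter $\alpha$ at $w$ of every infinite-dimensional automorphic representation that contributes to the cohomology of $X_\ba$ or of $S$. Whenever $m_1,\dots,m_n$ are integers, not all zero, with $\sum_jm_j=0$ and $|m_j|\le f$, the product $\prod_j\alpha_j^{m_j}$ is not a root of unity.
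\end{definition}

We quote the automorphic input.

\begin{proposition}\label{prop:auto}
The following statements hold.
\begin{enumerate}
\item An automorphic representation that contributes to $\CC[S]$ is one-dimensional or tempered at $w$.
\item For $j\ne d$, every class in $H^j(X_\ba)$ is invariant.
\item If $p>2$ and $w$ is general, then every Tate class in $H^d(X_\ba)$ is the sum of an invariant class and the class of a basic cycle.
\end{enumerate}
\end{proposition}

\begin{proof}
Base change and the Jacquet--Langlands correspondence attach to the representations in question discrete automorphic representations of $\mathrm{GL}_n$ over $E$; see \cite{Clo93}, \cite[Appendix~A]{Lab99} and \cite[Chapter~VI]{HT01}. Since $n$ is prime, these are characters or cuspidal. The cuspidal ones are tempered by \cite[Theorem~1.2]{Car12}. This gives (1). Together with the description of the Frobenius eigenvalues in \cite[Theorem~1]{Kot92b}, it also gives (2); see \cite{Clo93}. Statement (3) is \cite[Theorem~1.1.4(3)]{XZ17}, applied to the infinite-dimensional representations.
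\end{proof}

\begin{lemma}\label{lem:taut}
The invariant classes on $X_\ba$ are the classes of tautological cycles. They satisfy Poincar\'e duality and the Hodge--Riemann relations for $\eta$. The middle-dimensional ones are orthogonal to $\cB_\alpha$ for every tempered $\alpha$.
\end{lemma}

\begin{proof}
The scheme $X_\ba$, the bundles $\omega_i$ and the Hecke action lift to characteristic $0$. So the first two assertions can be checked on the complex Shimura varieties. By Matsushima's formula and strong approximation, the invariant classes are those represented on each component by invariant forms on the symmetric domain. These forms give the cohomology of the compact dual $\prod_i\mathrm{Gr}(a_i,n)$, which is generated by Chern classes. Poincar\'e duality follows, and the Hodge--Riemann relations are the classical ones.

Let $\tau$ be tautological, $\phi\in\CC[S]_\alpha$ and $g\in\cU$ of weight $\ba-\bo$. Then $\langle g\phi,\tau\rangle=\langle\phi,g^\dagger\tau\rangle$. By Remark~\ref{rmk:hecke}, the function $g^\dagger\tau\in\CC[S]$ is invariant. By strong approximation it is a sum of forms from one-dimensional representations. Those are not tempered at $w$, so $g^\dagger\tau$ is orthogonal to $\phi$.
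\end{proof}

\begin{theorem}\label{thm:simple}
The following statements hold.
\begin{enumerate}
\item If $z$ is a basic cycle on $X_\ba$ such that $\eta\cdot z$ is numerically trivial, then $(-1)^{d/2}z\cdot\overline z\ge0$.
\item Suppose that $p>2$ and that $w$ is general. Let $z$ be any rational cycle of codimension $c\le d/2$ on $X_\ba$ whose cohomology class is non-zero and killed by $\eta^{d-2c+1}$. Then
\[
(-1)^c\,z\cdot z\cdot\eta^{d-2c}>0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition~\ref{prop:auto}(1), the space $\CC[S]$ is the sum of the invariant functions and the tempered eigenspaces. The action of $\cU$ preserves invariance. So by Theorem~\ref{thm:span} and Lemma~\ref{lem:taut}, the cycle $z$ is homologous to $\tau+z_1$, where $\tau$ is tautological and $z_1$ lies in the sum of the $\cB_\alpha$ with $\alpha$ tempered.

For every tautological $\tau'$ of codimension $d/2-1$ we have $z_1\cdot\eta\tau'=0$, and hence $\tau\cdot\eta\tau'=0$. By Poincar\'e duality $\tau$ is primitive. Therefore
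\[
\langle z,z\rangle=\langle\tau,\tau\rangle+\langle z_1,z_1\rangle,
\]
and both terms are non-negative by Lemma~\ref{lem:taut} and Theorem~\ref{thm:main}(1).

(2) For $c<d/2$, the claim follows from Proposition~\ref{prop:auto}(2) and Lemma~\ref{lem:taut}. For $c=d/2$, Proposition~\ref{prop:auto}(3) shows that $z$ is again homologous to a cycle $\tau+z_1$ as above, and $\tau$ is primitive as before. Since $w$ is general, every tempered $\alpha$ that occurs has distinct elements. So by Theorem~\ref{thm:main}(3), $\langle z_1,z_1\rangle>0$ unless $z_1=0$. Likewise $\langle\tau,\tau\rangle>0$ unless the class of $\tau$ vanishes. The class of $z$ is non-zero, so $\langle z,z\rangle>0$.
\end{proof}

\begin{thebibliography}{Kot92b+}

\bibitem[Anc21]{Anc21} G.~Ancona, \emph{Standard conjectures for abelian fourfolds}, Invent. Math. \textbf{223} (2021), 149--212.

\bibitem[Car12]{Car12} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012), 2311--2413.

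\bibitem[CKL10]{CKL10} S.~Cautis, J.~Kamnitzer and A.~Licata, \emph{Categorical geometric skew Howe duality}, Invent. Math. \textbf{180} (2010), 111--159.

\bibitem[CFK10]{CFK10} V.~Chari, G.~Fourier and T.~Khandai, \emph{A categorical approach to Weyl modules}, Transform. Groups \textbf{15} (2010), 517--549.

\bibitem[CP86]{CP86} V.~Chari and A.~Pressley, \emph{New unitary representations of loop groups}, Math. Ann. \textbf{275} (1986), 87--104.

\bibitem[CP01]{CP01} V.~Chari and A.~Pressley, \emph{Weyl modules for classical and quantum affine algebras}, Represent. Theory \textbf{5} (2001), 191--223.

\bibitem[Clo93]{Clo93} L.~Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. \textbf{72} (1993), 757--795.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, Berlin, 1998.

\bibitem[Gin91]{Gin91} V.~Ginzburg, \emph{Lagrangian construction of the enveloping algebra $U(\mathrm{sl}_n)$}, C. R. Acad. Sci. Paris S\'er.~I Math. \textbf{312} (1991), 907--912.

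\bibitem[Gro69]{Gro69} A.~Grothendieck, \emph{Standard conjectures on algebraic cycles}, in: \emph{Algebraic Geometry} (Bombay, 1968), pp.~193--199, Oxford Univ. Press, London, 1969.

\bibitem[HT01]{HT01} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud., vol.~151, Princeton Univ. Press, 2001.

\bibitem[HTX17]{HTX17} D.~Helm, Y.~Tian and L.~Xiao, \emph{Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory \textbf{11} (2017), 2213--2288.

\bibitem[Hof25]{Hof25} M.~Hoff, \emph{The EKOR stratification on the Siegel modular variety with parahoric level structure}, \'Epijournal G\'eom. Alg\'ebrique \textbf{9} (2025), Article~5.

\bibitem[Ito05]{Ito05} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. \textbf{159} (2005), 607--656.

\bibitem[Kac90]{Kac90} V.~G.~Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.

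\bibitem[Kot92a]{Kot92a} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem[Kot92b]{Kot92b} R.~Kottwitz, \emph{On the $\lambda$-adic representations associated to some simple Shimura varieties}, Invent. Math. \textbf{108} (1992), 653--665.

\bibitem[Lab99]{Lab99} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base} (Appendix~A with L.~Clozel), Ast\'erisque \textbf{257} (1999).

\bibitem[Lan11]{Lan11} K.-W.~Lan, \emph{Elevators for degenerations of PEL structures}, Math. Res. Lett. \textbf{18} (2011), 889--907.

\bibitem[Nak98]{Nak98} H.~Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. \textbf{91} (1998), 515--560.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (2026), available at \texttt{github.com/openai/math}.

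\bibitem[RZ96]{RZ96} M.~Rapoport and T.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud., vol.~141, Princeton Univ. Press, 1996.

\bibitem[TX19]{TX19} Y.~Tian and L.~Xiao, \emph{Tate cycles on some quaternionic Shimura varieties mod $p$}, Duke Math. J. \textbf{168} (2019), 1551--1639.

\bibitem[XZ17]{XZ17} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, preprint arXiv:1707.05700 (2017).

\end{thebibliography}
\end{document}
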